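\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{mtw}{Main Theorem}
\newtheorem{twi}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\dw}{d_{\mathcal W}}
\newcommand{\ag}{A(\gamma)}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Central extensions and the Haagerup property]{Central extensions preserve neither the Haagerup property nor coarse embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group with the Haagerup property and a central extension of it, with kernel $\Z$, that does not embed coarsely into a Hilbert space. The kernel has relative property (T). This answers a question of Cherix, Cowling, Jolissaint, Julg and Valette, and a question of Dadarlat and Guentner. The group has an infinite graphical small cancellation presentation, and the main step is the linear separation property for its walls. It follows also that a non-exact group can admit a bi-Lipschitz embedding into $\ell^1$.
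\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A finitely generated group \emph{embeds coarsely} into a Banach space if it admits a Lipschitz map $\Phi$ to that space such that $\|\Phi(x)-\Phi(y)\|$ tends to infinity with the word distance $d(x,y)$. It has the \emph{Haagerup property} if an orbit map of an isometric action on a Hilbert space is such an embedding. The Haagerup property implies the Baum--Connes conjecture \cite{HK}, and a coarse embedding into a Hilbert space implies its coarse version \cite{Yu}. It is therefore important to know which constructions preserve the two properties.

Extensions in general do not. For the Haagerup property the classical example is $\Z^2\rtimes SL_2(\Z)$. For coarse embeddability the first examples were found by Arzhantseva and Tessera \cite{AT2}, using permutational wreath products. In all these examples the obstruction comes from the action of the quotient on the kernel.

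For \emph{central} extensions this action is trivial. Whether the Haagerup property passes to central extensions is one of the questions in the book by Cherix, Cowling, Jolissaint, Julg and Valette \cite[Chapter~7]{CCJJV}. It is proved there that the universal cover of $SU(n,1)$ has the property. Dadarlat and Guentner \cite{DG} showed that an extension embeds coarsely into a Hilbert space if the kernel does and the quotient is exact (that is, has Yu's property A). They pointed out that, for a quotient which is only coarsely embeddable, even the case of a central kernel $\Z$ was unknown. To our knowledge both questions have remained open. We answer them negatively, with a single example.

\begin{mtw}
There is a finitely generated group $G$ with the Haagerup property such that, for every countable abelian group $Z$, there is a finitely generated central extension
\[
1\to Z\to E\to G\to 1
\]
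with the following properties.
\begin{enumerate}
\item The pair $(E,Z)$ has relative property \textup{(T)}.
\item If $Z$ is infinite, then $E$ does not embed coarsely into a Hilbert space, nor into any uniformly curved Banach space.
\end{enumerate}
\end{mtw}

Relative property (T) means that every unitary representation of $E$ with almost invariant vectors has a nonzero $Z$--invariant vector. Uniformly curved spaces are defined in Section~\ref{s:ext}. They include the spaces $L^p$ for $1<p<\infty$.

\begin{cor}
\label{c:Z}
Among finitely generated groups, neither the Haagerup property nor coarse embeddability into a Hilbert space is preserved by central extensions with kernel $\Z$.
\end{cor}

Decomposing over the characters of the kernel gives a statement about operator algebras.

\begin{cor}
\label{c:vN}
A direct integral of finite von Neumann algebras with the Haagerup property need not have the Haagerup property.
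\end{cor}

The group $G$ is defined by a graphical presentation whose relators are the $\Z/2$--homology covers of a sequence of expanders. To prove that it has the Haagerup property we use the method that Arzhantseva and Osajda \cite{AO1} introduced for infinite classical $C'(1/6)$ presentations. A wall may cross a geodesic many times. They show that, in each relator running along the geodesic, only a controlled proportion of the walls return to it. A covering argument then gives a global estimate, whatever the sizes of the relators. In our setting this yields the \emph{linear separation property}.

\begin{twi}
\label{t:lsp}
The group $G$ carries a left-invariant structure of a space with walls whose wall pseudo-metric $\dw$ satisfies $\frac1{30}d\leqslant \dw\leqslant d$, where $d$ is a word metric.
\end{twi}

This has a consequence of its own. The \emph{Hilbert space compression} of a group is the supremum of the exponents $\alpha$ for which there is a coarse embedding into a Hilbert space with $\|\Phi(x)-\Phi(y)\|\geqslant d(x,y)^\alpha$. Guentner and Kaminker \cite{GK} proved that compression greater than $1/2$ implies exactness. Their bound cannot be lowered.

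\begin{cor}
\label{c:GK}
The group $G$ is not exact and admits a bi-Lipschitz embedding into $\ell^1$. Its Hilbert space compression equals $1/2$.
\end{cor}

The first non-exact groups with the Haagerup property were constructed by Osajda \cite{Osa}, and $G$ is a variant of his groups. Section~\ref{s:final} explains what is changed and why.

Both assertions about $E$ in Main Theorem come from the following bound, which is uniform over the whole kernel.

\begin{twi}
\label{t:bound}
For every uniformly curved Banach space $\cB$ there is a constant $C$ such that, for every $1$--Lipschitz map $\Phi\colon E\to\cB$ and every $z\in Z$,
\[
\inf_{x\in E}\|\Phi(xz)-\Phi(x)\|\leqslant C.
\]
\end{twi}

The idea is as follows. A character of $Z$ attaches phases to the edges of an expander, and for suitable phases the twisted Laplacian is bounded away from zero. Passing to the homology cover destroys expansion and creates walls. However, it changes the phases only by signs, and signs disappear on squaring.

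\section{Preliminaries}
\label{s:prelim}

We use the graphical small cancellation theory of Gromov \cite{Gro}, as developed in \cite{Oll,Gru,GS}. Paths are edge paths, and $|\alpha|$ is the length of the path $\alpha$. A subgraph is \emph{convex} if it contains every geodesic between two of its vertices.

Let $S$ be a finite set, and let $\Gamma$ be a disjoint union of finite connected graphs whose edges are oriented and labelled by elements of $S$. We assume that distinct edges with the same label have distinct origins and distinct termini. \emph{Label-preserving} maps preserve orientations as well. The group $G(\Gamma)$ is the quotient of the free group $F=F(S)$ by the normal closure of the labels of all closed paths in $\Gamma$. A \emph{piece} is a path $\alpha$ in $\Gamma$, without backtracking, whose label is also read along a path that is not the image of $\alpha$ under a label-preserving automorphism of $\Gamma$.

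\begin{tw}
\label{t:gsc}
Suppose that every piece has length less than one sixth of the girth of its component. Let $X$ be the Cayley graph of $G(\Gamma)$ with respect to $S$.
\begin{enumerate}
\item[(a)] Every label-preserving map from a component of $\Gamma$ to $X$ is an isometric embedding with convex image.
\item[(b)] Let $c$ be an embedded cycle in $X$ which is not the image of an embedded cycle of $\Gamma$. Then $c$ has two subpaths with disjoint interiors, each of which is the image of an arc of an embedded cycle of $\Gamma$ whose complementary arc is a concatenation of at most three pieces.
\item[(c)] If $\Gamma$ has no nontrivial label-preserving automorphism, then the presentation of $G(\Gamma)$ given by free bases of the fundamental groups of the components has an aspherical presentation complex.
\end{enumerate}
\end{tw}

Part (a) is \cite[Lemma~2.15]{GS}. Part (b) is Greendlinger's lemma, obtained by applying \cite[Theorem~V.4.3]{LS} to the diagram given by \cite[Lemma~2.13]{Gru}. Part (c) is \cite[Theorem~2.18]{Gru}.

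A \emph{space with walls} is a set with an indexed family of partitions into two classes, such that the number $\dw(x,y)$ of those separating $x$ from $y$ is always finite. A group acting on such a space with $\dw(x,gx)\to\infty$ as $g\to\infty$ has the Haagerup property; see \cite{CMV}.

\subsection{Local-to-global density principle}

\begin{lem}[{\cite[Lemma~2.1]{AO1}}]
\label{l:lgd}
Let $A$ be a set of edges of a finite embedded path $\gamma$. Suppose that every edge of $\gamma$ lies in a subpath $I$ containing at least $c|I|$ edges of $A$. Then $|A|\geqslant c|\gamma|/2$.
\end{lem}

\begin{proof}
A minimal family of such subpaths covering all edges covers each edge at most twice. Sum the hypothesis over this family.
\end{proof}

\section{The group}
\label{s:group}

\subsection{Expanders}
We use the graphs $X^{13,q}$ of Lubotzky, Phillips and Sarnak \cite{LPS}, where $q\equiv1\pmod 4$ is a large prime. Such a graph is the connected $14$--regular Cayley graph of a group of order $N\leqslant q^3$, with respect to seven generators $a_1,\dots,a_7$. Its girth is at least $2\log_{13}q$, its diameter is at most $2\log_{13}N+2$, and the nonzero eigenvalues of its Laplacian are at least $14-2\sqrt{13}>6$.

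Choose a sequence $\Theta_1,\Theta_2,\dots$ of these graphs whose girths satisfy $g_1\geqslant100$ and $g_{n+1}\geqslant g_n+100$. Let $N_n$ be the number of vertices of $\Theta_n$, and put
\[
\lambda=\tfrac1{100},\qquad m_n=\lceil\lambda g_n\rceil,\qquad K=13^{150}.
\]
The integers $m_n$ increase strictly, and
\begin{equation}
\label{e:size}
\operatorname{diam}\Theta_n\leqslant 4g_n,\qquad N_n\leqslant K^{m_n}.
\end{equation}
The edge from $x$ to $xa_l$ is said to be of \emph{type} $l$, and is oriented in this direction.

\subsection{A labelling with small pieces}
We colour the edges with $L$ colours and label each edge by its type and its colour. Thus $S=\{1,\dots,7\}\times\{1,\dots,L\}$. Osajda \cite{Osa} used the Lov\'asz Local Lemma to make the labels of long paths unique. We need the same for trees with many edges, even if their diameter is small.

\begin{lem}
\label{l:label}
For $L$ large enough there is a colouring with the following property. If $T\subseteq\Theta_i$ is a tree with $m_i$ edges and $\varphi\colon T\to\Theta_n$ is label-preserving, then $n=i$ and $\varphi$ is the inclusion.
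\end{lem}

\begin{proof}
A map $T\to\Theta_n$ preserving types and orientations is locally injective, and is determined by the image of one vertex. It is injective if $T$ has fewer than $g_n$ edges. So it suffices to treat $i\leqslant n$: if $n<i$, we restrict $\varphi$ to a subtree with $m_n$ edges and invert it.

Suppose that $\Theta_1,\dots,\Theta_{n-1}$ are coloured. Colour the edges of $\Theta_n$ independently and uniformly at random. Consider $i\leqslant n$, a tree $T\subseteq\Theta_i$ with $m_i$ edges, and a map $\varphi\colon T\to\Theta_n$ which preserves types and orientations and is not the inclusion. Let $B$ be the event that $\varphi$ preserves colours, and call $i$ its level. This event depends on at most $2m_i$ edges of $\Theta_n$.

If $i<n$, then $B$ has probability $L^{-m_i}$. If $i=n$, then $\varphi$ is the restriction of a nontrivial left translation, so it fixes no edge. The $m_n$ conditions ``$e$ and $\varphi(e)$ have the same colour'' split into open chains and closed chains of length at least two. Omitting one condition from each closed chain leaves at least $m_n/2$ independent ones. In both cases $\mathbb P(B)\leqslant L^{-m_i/2}$.

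An edge $e$ of $\Theta_n$ lies in at most $14^{2m}$ trees with $m$ edges, since each is traced by a closed path of length $2m$ from the origin of $e$. Hence at most $2\cdot14^{2m_i}N_i$ events of level $i$ depend on $e$. For $B$ of level $i$ put $x_B=4^{m_i}L^{-m_i/2}$. Fix $L$ with $4\cdot14^2K/\sqrt L\leqslant1/5$; this choice does not depend on $n$. By \eqref{e:size},
\[
\sum_{B\text{ depends on }e}x_B\leqslant 2\sum_{m\geqslant1}5^{-m}=\frac12 .
\]
So the product of the numbers $1-x_B$ over these events is at least $1/2$. Write $B'\sim B$ if the two events depend on a common edge. For $B$ of level $i$ we get
\[
x_B\prod_{B'\sim B}(1-x_{B'})\geqslant x_B\,2^{-2m_i}\geqslant\mathbb P(B).
\]
This is the hypothesis of the Local Lemma \cite[Lemma~5.1.1]{AS}. Thus, with positive probability, none of the events occurs.
\end{proof}

\subsection{Relators}
Fix such a labelling. Let $R_n\to\Theta_n$ be the \emph{$\Z/2$--homology cover}, with the lifted labelling. It is a regular cover with deck group $H_1(\Theta_n;\Z/2)$. A closed path in $\Theta_n$ lifts to a closed path exactly when it traverses every edge an even number of times. We define
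\[
G=G\Bigl(\bigsqcup_n R_n\Bigr),\qquad G_0=G\Bigl(\bigsqcup_n\Theta_n\Bigr).
\]

A connected subgraph $T\subseteq R_i$ with $m_i$ edges is a tree and projects injectively to $\Theta_i$. So Lemma~\ref{l:label} gives:
\begin{equation}
\label{e:deck}
\begin{gathered}
\text{if $T\to R_n$ is label-preserving, then $n=i$}\\
\text{and the map is the restriction of a deck transformation.}
\end{gathered}
\end{equation}
In particular, in each of the two presentations, the pieces in the $n$th component have length less than $\lambda g_n$. Thus Theorem~\ref{t:gsc}(a,b) applies to $G$, and Theorem~\ref{t:gsc}(c) applies to $G_0$.

Let $X$ be the Cayley graph of $G$, with its path metric $d$. A \emph{relator} is the image $r$ of a label-preserving map $R_n\to X$, and we then write $g(r)=g_n$. It is a convex copy of $R_n$, of girth at least $g(r)$. By \eqref{e:deck}, its identification with $R_n$ is unique up to a deck transformation.

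\begin{lem}
\label{l:piece}
If two distinct relators $r,r'$ meet, then $r\cap r'$ is connected and has fewer than $\lambda\min\{g(r),g(r')\}$ edges.
\end{lem}

\begin{proof}
The intersection is convex, hence connected. Suppose that $r$ is a copy of $R_i$ and that $r\cap r'$ has at least $m_i$ edges. Apply \eqref{e:deck} to a connected subgraph with exactly $m_i$ edges. The maps defining $r$ and $r'$ then differ by a deck transformation, so $r=r'$.
\end{proof}

\section{Walls}
\label{s:walls}

The construction of walls goes back to Wise \cite{W1,W2}; for homology covers see also \cite{AGS}. A \emph{wall of a relator} $r\cong R_n$ is the set of all edges of $r$ lying over one edge of $\Theta_n$. The second part of the next lemma is an argument of Ostrovskii \cite{Ost}.

\begin{lem}
\label{l:inrel}
Let $r$ be a relator.
\begin{enumerate}
\item[(a)] Two distinct edges in a wall of $r$ are at distance at least $g(r)-1$.
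\item[(b)] If $I$ is a geodesic in $r$, then at least $|I|/9$ walls of $r$ contain an odd number of edges of $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $r$ with $R_n$.

(a) Let $\alpha$ be a shortest path from a vertex of $e$ to a vertex of $e'$. The path $e\alpha e'$ does not backtrack, and its first and last edges have the same projection. So the projection of $e\alpha$ contains a cycle, and $1+|\alpha|\geqslant g_n$.

(b) Let $x,y$ be the endpoints of $I$, with projections $\bar x,\bar y$. Let $c$ be the set of edges of $\Theta_n$ that the projection of $I$ traverses an odd number of times. Modulo $2$ its boundary is $\bar x+\bar y$. So $c$ is an edge-disjoint union of a path from $\bar x$ to $\bar y$ and at most $|c|/g_n$ cycles.

Starting at $\bar x$, go to each cycle along a geodesic, go around it, and come back the same way. Then follow the path to $\bar y$. By \eqref{e:size} the total length is at most $|c|+8g_n\cdot|c|/g_n=9|c|$. This path defines the chain $c$ modulo $2$, so its lift at $x$ ends at $y$. Hence $|I|\leqslant9|c|$.
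\end{proof}

Consider the equivalence relation on the edges of $X$ generated by lying in a common wall of a relator. Its classes are the \emph{walls of $X$}. A wall $W$ of $X$ meets each relator in a union of walls of that relator. So every closed path in a relator crosses $W$ an even number of times. Such paths generate $H_1(X)$, and hence the same holds for every closed path in $X$.

We say that $W$ \emph{separates} two vertices if the paths between them cross $W$ an odd number of times. This makes $G$ a space with walls, invariant under left translations, and $\dw\leqslant d$.

\medskip

To follow a wall through several relators we need a version of Wise's convexity of hypercarriers. A \emph{chain} is a sequence of relators $r_1,\dots,r_k$ in which consecutive terms are distinct and meet, and
\[
d(r_{j-1}\cap r_j,\ r_j\cap r_{j+1})\geqslant g(r_j)/2\qquad\text{for }1<j<k.
\]

\begin{lem}
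\label{l:chain}
In a chain, $r_i\cap r_j=\emptyset$ whenever $|i-j|\geqslant2$, and the union $D=r_1\cup\dots\cup r_k$ is convex.
\end{lem}

\begin{proof}
We use induction on $k$. The case $k=1$ is Theorem~\ref{t:gsc}(a), so let $k\geqslant2$.

The graph $r_k\cap(r_1\cup\dots\cup r_{k-1})$ is convex, hence connected. It is the union of the nonempty graph $r_k\cap r_{k-1}$ and of $r_k\cap(r_1\cup\dots\cup r_{k-2})$. These are disjoint: by induction a common vertex would lie in $r_{k-2}\cap r_{k-1}\cap r_k$, which is empty. So the second graph is empty. This proves the first assertion.

Next we claim that
\begin{equation}
\label{e:short}
|\beta|<2\lambda g(r)
\end{equation}
for every relator $r$ not in the chain and every embedded path $\beta\subseteq r\cap D$. Suppose that $\beta$ meets $r_i$ and $r_j$ with $j\geqslant i+2$. By the first assertion it has a subpath in $r_{i+1}$ joining $r_i$ to $r_{i+2}$. This subpath has length at least $g(r_{i+1})/2$, contrary to Lemma~\ref{l:piece}. So $\beta$ lies in the union of two terms of the chain, and Lemma~\ref{l:piece} gives \eqref{e:short}.

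Suppose that $D$ is not convex. Then there is a nontrivial geodesic $\gamma$ meeting $D$ exactly in its endpoints. Join these by a shortest path $\sigma$ in $D$, and apply Theorem~\ref{t:gsc}(b) to the embedded cycle $\gamma\cup\sigma$. We obtain a relator $r$ and an embedded cycle $\alpha\alpha'$ in $r$, where $|\alpha'|<3\lambda g(r)$ and $\alpha$ consists of a subpath of $\gamma$ and a subpath of $\sigma$. Indeed, if $\gamma\cup\sigma$ lies in a relator, we take it for $\alpha$. Otherwise, one of the two subpaths given by the theorem has at most one endpoint of $\gamma$ in its interior, and we take that one.

If $r$ is not in the chain, the part of $\alpha$ in $\sigma$ is shorter than $2\lambda g(r)$ by \eqref{e:short}. If $r$ is in the chain, then $\alpha$ has no edge of $\gamma$. It is then a subpath of $\sigma$ in the convex graph $r\subseteq D$, so it is a geodesic of $X$.

In both cases $\alpha\alpha'$ consists of a geodesic and a path shorter than $5\lambda g(r)$. Its length is thus less than $10\lambda g(r)$, which is less than the girth of $r$. This is a contradiction.
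\end{proof}

\section{Linear separation property}
\label{s:lsp}

Fix a geodesic $\gamma$ from $p$ to $q$ in $X$. From each wall separating $p$ and $q$ select its first edge on $\gamma$, and let $\ag$ be the set of selected edges. Then $|\ag|=\dw(p,q)$.

For a relator $r$, the intersection $I_r=r\cap\gamma$ is empty or a subpath of $\gamma$. We call $r$ \emph{heavy} if $|I_r|\geqslant g(r)/2$. Two distinct heavy relators $r,r'$ are \emph{neighbours} if $I_r\cap I_{r'}\neq\emptyset$.

\subsection{Local estimate on $|\ag|$}

\begin{lem}
\label{l:two}
A heavy relator has at most two neighbours.
\end{lem}

\begin{proof}
If $r'$ is heavy, then $I_{r'}$ is not covered by one or two other relators, by Lemma~\ref{l:piece}. So for each neighbour $r'$ of $r$, the path $I_{r'}$ extends beyond an endpoint of $I_r$. Suppose that two neighbours $r',r''$ extend beyond the same endpoint, and that $I_{r''}$ reaches at least as far as $I_{r'}$. Since $I_{r'}$ does not contain $I_r$, we get $I_{r'}\subseteq I_r\cup I_{r''}$, which is impossible.
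\end{proof}

A \emph{gallery} is a sequence $e_0,r_1,e_1,\dots,r_k,e_k$, with $k\geqslant1$, where $e_{j-1},e_j$ are distinct edges in one wall of the relator $r_j$, and $r_j\neq r_{j+1}$. Any two distinct edges in a wall of $X$ are joined by a gallery: take a shortest sequence witnessing their equivalence.

\begin{lem}
\label{l:gallery}
If the edges $e_0,e_k$ of a gallery lie on $\gamma$, then all the $r_j$ are heavy, and consecutive ones are neighbours.
\end{lem}

\begin{proof}
Put $P_0=e_0$, $P_k=e_k$, and $P_j=r_j\cap r_{j+1}$ for $0<j<k$. Thus $P_j$ contains $e_j$. By Lemmas~\ref{l:piece} and~\ref{l:inrel}(a),
\[
d(P_{j-1},P_j)\geqslant g(r_j)-1-2\lambda g(r_j)\geqslant g(r_j)/2\qquad(1\leqslant j\leqslant k).
\]
So $r_1,\dots,r_k$ is a chain. By Lemma~\ref{l:chain}, the part of $\gamma$ from $e_0$ to $e_k$ lies in its union. For $0<j<k$ the graphs $r_1\cup\dots\cup r_j$ and $r_{j+1}\cup\dots\cup r_k$ meet exactly in $P_j$, so $\gamma$ meets $P_j$. Therefore $I_{r_j}$ meets both $P_{j-1}$ and $P_j$, and both claims follow.
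\end{proof}

\begin{lem}[Local density of $\ag$]
\label{l:local}
If $r$ is heavy, then $I_r$ contains at least $|I_r|/15$ edges of $\ag$. An edge of $\gamma$ lying in no heavy relator belongs to $\ag$.
\end{lem}

\begin{proof}
If an edge of $\gamma$ lies in no heavy relator, then by Lemma~\ref{l:gallery} its wall contains no other edge of $\gamma$. This proves the second assertion.

Let $r$ be heavy. Let $w$ be a wall of $r$ containing an odd number of edges of $I_r$, and let $W\supseteq w$ be the corresponding wall of $X$. Call $w$ \emph{returning} if $W$ contains an edge of $\gamma$ outside $w$. If $w$ is not returning, then $W$ separates $p$ from $q$, and $w$ contains an edge of $\ag$ lying in $I_r$.

Suppose that $w$ is returning. Take a gallery from an edge $e_0\in w$ of $I_r$ to an edge $e_k\notin w$ of $\gamma$. There are two cases.

\smallskip
\noindent\emph{Case 1: $r_1\neq r$.} By Lemma~\ref{l:gallery}, $r_1$ is heavy. It contains $e_0$, so it is a neighbour of $r$.

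\smallskip
\noindent\emph{Case 2: $r_1=r$.} Then $e_1\in w$, so $k\geqslant2$. By Lemma~\ref{l:gallery}, $r_2$ is a neighbour of $r$, and it contains $e_1$.

\smallskip
In both cases $w$ contains an edge of $r\cap r'$ for some neighbour $r'$ of $r$. By Lemmas~\ref{l:piece} and~\ref{l:two}, there are fewer than $2\lambda g(r)\leqslant4\lambda|I_r|$ such edges. Together with Lemma~\ref{l:inrel}(b), this shows that $I_r$ contains at least
\[
\Bigl(\frac19-4\lambda\Bigr)|I_r|\geqslant\frac{|I_r|}{15}
\]
edges of $\ag$.
\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Theorem~\ref{t:lsp}]
Cover $\gamma$ by the paths $I_r$, for $r$ heavy, and by the remaining single edges. Lemmas~\ref{l:local} and~\ref{l:lgd} give $\dw(p,q)=|\ag|\geqslant d(p,q)/30$.
\end{proof}

In particular, $G$ has the Haagerup property.

\section{Central extensions}
\label{s:ext}

\subsection{Construction}
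The graph $\Theta_n$ has $N_n$ edges of type $7$. Give them the weights $\kappa(e)=1,2,\dots,N_n$, in any order, and put $\kappa(e)=0$ on all other edges. For a path $c$ in $\Theta_n$ or in a cover of it, let $\kappa(c)$ be the sum of the weights along $c$, with signs given by the orientations.

Let $\Theta_n'$ be obtained from $\Theta_n$ by deleting the edges of type $7$. Write $e^-,e^+$ for the origin and the terminus of an edge $e$. Let $v$ be a complex function on the vertices with sum zero. The deleted edges contribute at most $4\|v\|^2$ to $\sum_e|v(e^-)-v(e^+)|^2$, and the whole sum is at least $6\|v\|^2$. Hence
\begin{equation}
\label{e:gap}
\sum_{e\subseteq\Theta'_n}|v(e^-)-v(e^+)|^2\geqslant2\|v\|^2 .
\end{equation}
So the graphs $\Theta'_n$ are expanders too. In particular they are connected, of diameter $O(\log N_n)$.

Let $K_0$ be the kernel of $F\to G_0$. By Theorem~\ref{t:gsc}(c), the abelianization of $K_0$ is a free $\Z G_0$--module on the defining relations. Taking coinvariants, we get
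\[
K_0/[F,K_0]\cong\bigoplus_nH_1(\Theta_n;\Z),
\]
where the label of a closed path corresponds to its homology class. The homomorphism $\kappa\colon H_1(\Theta_n;\Z)\to\Z$ is onto, since the edge of weight $1$ can be closed up in $\Theta_n'$. Divide $F/[F,K_0]$ by the kernels of these homomorphisms. We obtain a central extension $E_0$ of $G_0$ by a free abelian group with basis $y_1,y_2,\dots$. In $E_0$, the label of a closed path $c$ in $\Theta_n$ equals $y_n^{\kappa(c)}$.

Let $E_\infty$ be the image of $F$ in $E_0\times G$. The label of a closed path $c$ in $R_n$ maps to $(y_n^{\kappa(c)},1)$. Here $\kappa(c)$ is even, and the value $2$ is attained by running twice around a closed path of weight $1$ in $\Theta_n$. So the kernel of $E_\infty\to G$ is central and free abelian, with basis $(y_n^2,1)$, $n\geqslant1$.

Now let $Z$ be a countable abelian group. Choose a sequence $z_1,z_2,\dots$ in which each element of $Z$ occurs infinitely often. Define $E$ as the quotient of $E_\infty$ by the kernel of the epimorphism $(y_n^2,1)\mapsto z_n$. Then $E$ is a central extension of $G$ with kernel $Z$, it is generated by $S$, and
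\begin{equation}
\label{e:hol}
\text{the label of a closed path $c$ in $R_n$ equals $z_n^{\kappa(c)/2}$ in $E$.}
\end{equation}

We give $E$ the word metric defined by $S$. Close up the edge of weight $b$ by a shortest path in $\Theta'_n$, and run twice around the resulting cycle. By \eqref{e:hol},
\begin{equation}
\label{e:dist}
d(1,z_n^b)=O(\log N_n)\qquad\text{uniformly for }1\leqslant b\leqslant N_n.
\end{equation}

\subsection{A spectral gap that survives the homology cover}
Fix $n$ and write $N=N_n$.

\begin{lem}
\label{l:twist}
Let $\zeta\in\mathbb C$ satisfy $|\zeta|=1$ and $|\zeta^2-1|\geqslant4/N$. For all signs $\varepsilon_e=\pm1$ and every complex function $u$ on the vertices of $\Theta_n$,
\[
\cE(u):=\sum_e\bigl|u(e^-)-\varepsilon_e\zeta^{\kappa(e)}u(e^+)\bigr|^2\geqslant\frac{\|u\|^2}{14}.
\]
\end{lem}

\begin{proof}
The map $s(\rho e^{i\theta})=\rho e^{2i\theta}$ of the complex plane is $2$--Lipschitz, preserves the modulus, and satisfies $s(\omega w)=\omega^2s(w)$ for $|\omega|=1$. Put $v=s\circ u$, and let
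\[
\cE_1=\sum_{e\subseteq\Theta_n'}|v(e^-)-v(e^+)|^2,\qquad
\cE_2=\sum_{e\text{ of type }7}|v(e^-)-\zeta^{2\kappa(e)}v(e^+)|^2 .
\]
Then $\|v\|=\|u\|$ and $\cE_1+\cE_2\leqslant4\cE(u)$. The signs have disappeared.

Write $v=\mu+v_0$, where $\mu$ is constant and $v_0$ has sum zero. By \eqref{e:gap}, $\|v_0\|^2\leqslant\cE_1/2$. Summing a geometric series gives
\[
\sum_{k=1}^N|1-\zeta^{2k}|^2\geqslant2N-\frac4{|1-\zeta^2|}\geqslant N .
\]
Each vertex is the origin of exactly one edge of type $7$, and the terminus of exactly one. So the triangle inequality in $\ell^2$ of these edges yields
\[
\sqrt N\,|\mu|\leqslant\sqrt{\cE_2}+2\|v_0\|\leqslant\sqrt{\cE_2}+\sqrt{2\cE_1}\leqslant\sqrt{3(\cE_1+\cE_2)} .
\]
Thus $\|u\|^2=N|\mu|^2+\|v_0\|^2\leqslant\frac72(\cE_1+\cE_2)\leqslant14\,\cE(u)$.
\end{proof}

Let $Y$ be the cover of $R_n$ whose vertices are the pairs $(x,k)$, with $x$ a vertex of $R_n$ and $k\in\Z$. An edge $e$ of $R_n$ lifts to the edges from $(e^-,k)$ to $(e^+,k+\kappa(e))$. Let $\Delta$ be the Laplacian of the $14$--regular graph $Y$, and put $b=\lfloor\sqrt N\rfloor$. We consider three operators on functions on the vertices of $Y$:
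\[
M=1-\frac{\Delta}{28},\qquad (Uf)(x,k)=f(x,k+2),\qquad P=\frac1b\sum_{j=0}^{b-1}U^j .
\]
They commute, and are given by doubly stochastic matrices.

\begin{prop}
\label{p:norm}
For every $J\geqslant1$, the norm of $M^J(1-P)$ on $\ell^2(Y)$ is at most
\[
\max\Bigl\{2\Bigl(1-\frac1{392}\Bigr)^J,\ \frac4{\sqrt N}\Bigr\}.
\]
\end{prop}

\begin{proof}
The abelian group $H_1(\Theta_n;\Z/2)\times\Z$ acts freely on $Y$, with quotient $\Theta_n$. Take the Fourier transform over this group. A character consists of a $\pm1$--valued character of the first factor and a complex number $\zeta$ of modulus one. On the corresponding fibre, $U$ is multiplication by $\zeta^2$, and $\Delta$ has the quadratic form $\cE$ of Lemma~\ref{l:twist}, for some choice of signs. Moreover $0\leqslant M\leqslant1$.

If $|\zeta^2-1|\geqslant4/N$, then on this fibre $M\leqslant1-\frac1{14\cdot28}$, while $|1-P|\leqslant2$. Otherwise $|1-P|\leqslant b\,|\zeta^2-1|\leqslant4/\sqrt N$.
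\end{proof}

\subsection{Proofs of the main results}
Following Pisier \cite{Pis}, a Banach space $\cB$ is \emph{uniformly curved} if for every $\varepsilon>0$ there is $\delta>0$ with the following property. If an operator is a contraction on $L^1$ and on $L^\infty$ of a measure space, and has norm at most $\delta$ on $L^2$, then it has norm at most $\varepsilon$ on $\cB$--valued $L^2$. Hilbert spaces are clearly uniformly curved. By interpolation, so are the spaces $L^p$ with $1<p<\infty$.

\begin{proof}[Proof of Theorem~\ref{t:bound}]
The operator $\frac12M^J(1-P)$ is a contraction on $\ell^1(Y)$ and on $\ell^\infty(Y)$. So by Proposition~\ref{p:norm} there is $J$, depending only on $\cB$, such that for all large $n$
\begin{equation}
\label{e:half}
\|M^J(1-P)\|_{\ell^2(Y;\cB)\to\ell^2(Y;\cB)}\leqslant\tfrac12 .
\end{equation}
Given $z\in Z$, choose $n$ with $z_n=z$, so large that \eqref{e:half} holds and $d(1,z^b)\leqslant b$. The latter is possible by \eqref{e:dist}.

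By \eqref{e:hol}, the labels of closed paths in $Y$ are trivial in $E$. So there is a label-preserving map $\iota$ from $Y$ to the Cayley graph of $E$, defined separately on each component. The vertices $(x,k)$ and $(x,k+2)$ are joined by a lift of a closed path of weight $2$ in $R_n$. Hence $\iota(x,k+2)=\iota(x,k)z$.

Put $f=\Phi\circ\iota$ and $h=Uf-f$, so that
\[
h(y)=\Phi(\iota(y)z)-\Phi(\iota(y)).
\]
The function $h$ is bounded, by $d(1,z)$. It changes by at most $2$ along each edge, so $\|h-M^Jh\|_\infty\leqslant2J$. Furthermore $Ph=(U^bf-f)/b$, and so $\|M^JPh\|_\infty\leqslant d(1,z^b)/b\leqslant1$.

Let $Y_t$ be the finite set of vertices $(x,k)$ with $|k|\leqslant t$. On bounded $\cB$--valued functions consider the seminorm
\[
\|h'\|_*=\limsup_{t\to\infty}\Bigl(\frac1{|Y_t|}\sum_{y\in Y_t}\|h'(y)\|^2\Bigr)^{1/2}\leqslant\|h'\|_\infty .
\]
There is $t_0$ such that the values of $M^J(1-P)h$ on $Y_t$ depend only on the values of $h$ on $Y_{t+t_0}$. Apply \eqref{e:half} to the function equal to $h$ on $Y_{t+t_0}$ and to zero elsewhere. Since $|Y_{t+t_0}|/|Y_t|\to1$, we get $\|M^J(1-P)h\|_*\leqslant\frac12\|h\|_*$. Now the identity
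\[
h=(h-M^Jh)+M^JPh+M^J(1-P)h
\]
gives $\|h\|_*\leqslant2J+1+\frac12\|h\|_*$. Therefore $\inf_y\|h(y)\|\leqslant\|h\|_*\leqslant4J+2$, and we may take $C=4J+2$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The group $G$ has the Haagerup property by Theorem~\ref{t:lsp}.

(1) Let $C$ be the constant of Theorem~\ref{t:bound} for Hilbert spaces. Let $\pi$ be a unitary representation of $E$, and let $\xi$ be a unit vector moved at most $1/(2C)$ by each generator. Apply Theorem~\ref{t:bound} to $\Phi(x)=2C\pi(x)\xi$. We get $\|\pi(z)\xi-\xi\|\leqslant1/2$ for all $z\in Z$. The vector of least norm in the closed convex hull of $\pi(Z)\xi$ is then nonzero and $Z$--invariant.

(2) Suppose that $\Phi$ is a coarse embedding, rescaled to be $1$--Lipschitz. Then $\inf_x\|\Phi(xz)-\Phi(x)\|\to\infty$ as $d(1,z)\to\infty$. An infinite subgroup $Z$ is unbounded in $E$, so this contradicts Theorem~\ref{t:bound}.
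\end{proof}

Corollary~\ref{c:Z} is the case $Z=\Z$. We keep this choice for the two remaining proofs.

\begin{proof}[Proof of Corollary~\ref{c:vN}]
The von Neumann algebra of $E$ is the direct integral, over the characters of $\Z$, of twisted group von Neumann algebras of $G$. Normalized positive definite functions on $G$ define trace-preserving unital completely positive multipliers of each twisted algebra. These are compact on $\ell^2(G)$ when the functions vanish at infinity. So every fibre has the Haagerup property. The algebra of $E$ does not, since by Choda's theorem \cite{Cho} this would give the Haagerup property for $E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:GK}]
Send $x\in G$ to the characteristic function of the set of walls separating $x$ from $1$. The distance between the images of $x$ and $y$ is $\dw(x,y)$ in $\ell^1$, and $\dw(x,y)^{1/2}$ in $\ell^2$. By Theorem~\ref{t:lsp} the first embedding is bi-Lipschitz, and the compression is at least $1/2$. If $G$ were exact, then $E$ would embed coarsely into a Hilbert space by \cite{DG}. So $G$ is not exact, and by \cite{GK} its compression is at most $1/2$.
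\end{proof}

\section{Final remarks --- relations to work of Arzhantseva, Osajda and Tessera}
\label{s:final}

Arzhantseva and Osajda extended their linear separation theorem to graphical presentations in \cite{AO2}, under a lacunary walling condition. The need to control the number of edges in a piece, and not only its diameter, already appears there. It is visible in Case~2 of Lemma~\ref{l:local}: any edge of the tree $r\cap r'$ may carry a returning wall, and a tree can have exponentially many edges compared with its diameter.

In Osajda's construction \cite{Osa}, the labelling controls diameters, and further finite covers make the girth large compared with the pieces. The result is a proper action on a space with walls. We cannot use arbitrary further covers, for two reasons. Lemma~\ref{l:inrel}(b) needs the diameter of the base graph to be comparable to its girth. Lemma~\ref{l:twist} needs the cover to contribute only signs; a cover with a large cyclic deck group could cancel the phases $\zeta^{\kappa(e)}$. Lemma~\ref{l:label} is what allows us to take a single $\Z/2$--homology cover.

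Arzhantseva and Tessera showed in \cite{AT1} that expansion relative to a subgroup obstructs coarse embeddings, also into uniformly curved spaces. Theorem~\ref{t:bound} is an obstruction of this kind. In \cite{AT2} they used a group with the Haagerup property that maps onto a group containing expanders, as $G$ maps onto $G_0$. Their extensions are split, whereas a split central extension is a direct product. Here the expanders enter through a class in $H^2(G;Z)$. For $Z=\Z$ this class cannot be bounded, since $E$ would then be quasi-isometric to $\Z\times G$.

The group $G$ is infinitely presented and has torsion. We do not know whether Corollary~\ref{c:Z} holds among finitely presented groups, or among torsion-free groups. Nor do we know whether an exact group with the Haagerup property can have a central extension without it.

\end{document}
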